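\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\KV}[1]{\operatorname{K}_0(\mathit{Var}_{#1})}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mhat}{\widehat{\mathcal{M}}}
\newcommand{\St}{\mathcal{R}}
\newcommand{\Sn}{\mathfrak{S}}
\newcommand{\Lat}{\operatorname{Lat}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\res}{\operatorname{res}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{listprop}[thm]{List of properties}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
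\newtheorem{claim}[thm]{Claim}

\numberwithin{equation}{section}

\begin{document}
\title{On finite covers and the value ring of motivic integration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Grothendieck ring of varieties, motivic measure, permutation lattice}
\subjclass{14E18, 14C15, 19A22}
\begin{abstract}
We determine all relations between finite covers of a variety in the
completed Grothendieck ring over that variety. They are the relations
between the integral permutation lattices of the fibers, and they hold
already in the Grothendieck ring of stacks. We apply this to motivic
measures and to the motivic nearby fiber.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be a field of characteristic zero and let $\LL$ be the class of
the affine line. Motivic zeta functions and the motivic nearby fiber
have coefficients in (equivariant versions of) the ring
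$\M_S=\KV{S}[\LL^{-1}]$, see \cite{DenefLoeser} and \cite{nearby}. To
evaluate a zeta function one has to invert the classes $\LL^m-1$ as
well, which gives the Grothendieck ring $\St_S$ of stacks. General
motivic integrals lie in Kontsevich's completion $\Mhat_S$.

It is not known how much more than a motive is remembered by such a
value. We answer this question for varieties which are quasi-finite
over $S$. A relation between them holds in $\St_S$ if and only if it
holds in $\Mhat_S$, and if and only if it holds between the
\emph{integral} Chow motives of the fibers (Theorem~\ref{comparison}).
For instance, two finite \'etale schemes over a field have the same
class in either ring exactly when their permutation lattices are stably
isomorphic.

The main step is a statement in the Grothendieck ring itself. Suppose
that a finite group $G$ acts on a variety $Y$, not necessarily freely,
and that $H$ and $H'$ are subgroups with $\Z[G/H]\cong\Z[G/H']$. We show
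that $[H\backslash Y]-[H'\backslash Y]$ is annihilated by $\LL$ times a
product of factors $\LL^m-1$ which depends only on $G$
(Theorem~\ref{main}). It follows that non-isomorphic smooth projective
curves can have the same class in $\St_{\C}$, and that a field admits an
analogue of the virtual Poincar\'e polynomial of real points only if its
Galois groups are of a very special kind.

The closest earlier result is due to Ganz; we follow the account of
Becerra and Lupercio \cite[Section~2]{BL}. For distinct primes $p,q$ and
$G=(\Z/p)^2\times(\Z/q)^2$ he wrote down an isomorphism of permutation
lattices and compared the classes of the corresponding tori. This shows
that one particular combination of quotients by subgroups of a freely
acting $G$ is annihilated by a certain monic polynomial in $\LL$, and
hence vanishes in the completion. The idea of using tori in this way is
his. Our new ingredient is a way to replace $\LL$ by $\LL^n$ in such an
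identity while leaving the covers untouched: we take the Weil
restriction of the tori along the universal extension of degree $n$ and
sum over the irreducible polynomials. A Vandermonde determinant then
separates the powers of $\LL$.

Our method is restricted to relations which come from finite covers of a
common base. We do not know whether $\Mhat_k$ is determined by integral
Chow motives in positive dimension, and we obtain no information on the
poles of motivic zeta functions.

\subsection*{Conventions:}
All fields have characteristic zero. A \emph{variety} is a reduced
separated scheme of finite type over a field, and fiber products are
given their reduced structure. Groups and $G$-sets are finite, unless we
speak of an absolute Galois group. Actions on varieties are assumed to
be \emph{good}, that is, each orbit lies in an affine open subset. A
\emph{lattice} is a representation on a free abelian group of finite
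rank.

\section{Grothendieck rings and Burnside rings}
In this section we introduce the rings which we are going to compare,
and we state the results on lattices which will be used.

\subsection{Grothendieck rings of varieties}
For a variety $S$, the Grothendieck group $\KV{S}$ of varieties over $S$
is a ring under the fiber product. Let $\Sigma$ be the set of finite
products of the classes $\LL^m-1$, $m\ge1$. We put
$$\M_S=\KV{S}[\LL^{-1}],\qquad \St_S=\Sigma^{-1}\M_S .$$
For $S=\Spec k$ the latter is the Grothendieck ring of algebraic stacks
with affine stabilizers \cite{Ekedahl}; we will not need this
interpretation.

Let $F^m\subset\M_S$ be generated by the $[X]\LL^{-i}$ such that all
fibers of $X\to S$ have dimension at most $i-m$, and let
$\Mhat_S=\varprojlim\M_S/F^m$. The elements of $\Sigma$ are units in
$\Mhat_S$, so there is a homomorphism $\St_S\to\Mhat_S$. Taking the
fiber $x\mapsto x_s$ over a (not necessarily closed) point $s\in S$ is
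compatible with all these constructions.

\subsection{Burnside rings}
Let $B(G)$ be the Grothendieck ring of $G$-sets. For a subgroup $H$, the
\emph{mark} $\varphi_H\colon B(G)\to\Z$ counts the fixed points of $H$.
The marks identify $B(G)$ with a subring of finite index in a product of
copies of $\Z$, one for each conjugacy class of subgroups. In
particular, identities in $B(G)[[t]]$ can be checked on marks.

If $G$ acts on a variety $Y$, we obtain an additive map
$$\rho_Y\colon B(G)\longrightarrow\KV{G\backslash Y},\qquad
[A]\longmapsto[G\backslash(Y\times A)] .$$
It sends $[G/H]$ to $[H\backslash Y]$. We apply it to polynomials
coefficient by coefficient.

\begin{listprop}\label{rho}
\begin{enumerate}
\item If $Y$ is a disjoint union of invariant locally closed
subvarieties $Y_i$, then $\rho_Y$ is the sum of the direct images of
the $\rho_{Y_i}$.
\item If $Y=G\times^N Z$ is induced from a subgroup $N$, then
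$\rho_Y=\rho_Z\circ\res^G_N$.
\item If the action is free, $\rho_Y$ is a ring homomorphism.
\item If $G'$ acts on $Y'$, then
$\rho_{Y\times Y'}(xx')=\rho_Y(x)\boxtimes\rho_{Y'}(x')$, where
$x\in B(G)$ and $x'\in B(G')$ are regarded as elements of
$B(G\times G')$.
\end{enumerate}
\end{listprop}

The first property holds because in characteristic zero taking quotients
commutes with passing to invariant subvarieties. The third is descent
along the torsor $Y\to G\backslash Y$, and the other two are immediate.

\subsection{Permutation lattices}
\begin{defi}
An \emph{integral relation} is an element $[A]-[B]$ of $B(G)$ such that
the $G$-lattices $\Z[A]$ and $\Z[B]$ are isomorphic. The integral
relations form an ideal $I(G)$.
\end{defi}

Two lattices are in the same \emph{genus} if they become isomorphic over
$\Z_p$ for each prime $p$. A group is \emph{hypo-elementary} if for some
prime $p$ it has a normal $p$-subgroup with cyclic quotient. The
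following classical facts will only be needed from
Section~\ref{seccomparison} on.

\begin{thm}\label{classical}
\begin{enumerate}
\item \textup{(Roiter, \cite[\S31]{CR})} If the $G$-lattices $M$ and $M'$
are in the same genus, there is a lattice $P$ in the genus of $\Z[G]$
with $M\oplus\Z[G]\cong M'\oplus P$.
\item \textup{(\cite[\S49]{CR})} For each $P$ in the genus of $\Z[G]$
there are $h\ge1$ and $r\ge0$ with
$P^h\oplus\Z[G]^r\cong\Z[G]^{h+r}$.
\item \textup{(Oliver \cite{Oliver}, see also \cite[\S2]{EK})} If $P$ is
in the genus of $\Z[G]$ and $P\oplus M\cong\Z[G]\oplus M$ for some
lattice $M$, then $P\oplus\Z[C]\cong\Z[G]\oplus\Z[C]$ for some $G$-set
$C$.
\item \textup{(Conlon, \cite[\S81]{CR})} The lattices $\Z[A]$ and $\Z[B]$
are in the same genus if and only if $\varphi_H(A)=\varphi_H(B)$ for all
hypo-elementary subgroups $H$.
\end{enumerate}
\end{thm}

\section{The class of a quasi-trivial torus}
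For a $G$-set $A$, the group $G$ acts on $\Aff^A$ and on $\Gm^A$ by
permuting the coordinates. Over a field, the class of a twist of $\Gm^A$
was computed by R\"okaeus \cite{Rokaeus}. We need the relative version,
see \cite[Lemma~2.2]{BL}, and include a proof for completeness.

\begin{lem}\label{torus}
There is a polynomial $Q_A(t)\in B(G)[t]$ such that
\begin{equation}\label{marksQ}
\varphi_H(Q_A)=\prod_{O\in H\backslash A}(t^{|O|}-1)
\end{equation}
for all subgroups $H$. If $G$ acts freely on $Y$, then
$$[G\backslash(Y\times\Gm^A)]=\rho_Y(Q_A)(\LL)
\quad\text{in }\KV{G\backslash Y}.$$
\end{lem}

\begin{proof}
Let $C_{r,j}$ be the $G$-set of chains of subsets
$J_0\subsetneq\dots\subsetneq J_r=A$ with $|J_0|=j$, and put
$$Q_A(t)=\sum_{r,j}(-1)^r[C_{r,j}]\,t^j .$$
The chains fixed by $H$ are the chains in the Boolean lattice of unions
of $H$-orbits. For given $J_0$ their alternating number is the M\"obius
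function of the interval from $J_0$ to $A$, which is $(-1)^e$ if
$A-J_0$ consists of $e$ orbits. This proves (\ref{marksQ}).

Let $V_r$ be the disjoint union of the spaces $\Aff^{J_0}$ over all
chains of length $r$, and let $T_r\subset V_r$ be the union of the tori
$\Gm^{J_0}$. Recording the set of nonzero coordinates gives an
equivariant piecewise isomorphism between $V_r-T_r$ and $T_{r+1}$. As
$T_0=\Gm^A$, we get
$$[G\backslash(Y\times\Gm^A)]=\sum_r(-1)^r[G\backslash(Y\times V_r)].$$
Since the action is free, $G\backslash(Y\times V_r)$ is the disjoint
union over $j$ of vector bundles of rank $j$ on
$G\backslash(Y\times C_{r,j})$.
\end{proof}

\begin{rem}\label{coefficients}
Let $d=|A|$. From (\ref{marksQ}) we read off that
$$Q_A(t)=t^d-[A]\,t^{d-1}+\dots,$$
that $\epsilon_A:=Q_A(0)$ has square $1$, and that
$\Lambda_A:=\epsilon_AQ_A$ is the inverse of the power series
$\sum_j[\Sym^jA]\,t^j$. In particular $\Lambda_A=1-[A]\,t+\dots$.
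\end{rem}

\begin{cor}\label{isotori}
If $\Z[A]\cong\Z[B]$ and $G$ acts freely on $Y$, then the polynomial
$\rho_Y(Q_A-Q_B)$ vanishes at $t=\LL$.
\end{cor}

\begin{proof}
The character lattice of $\Gm^A$ is $\Z[A]$. Hence $\Gm^A$ and $\Gm^B$
are isomorphic as $G$-varieties.
\end{proof}

\section{The class of the irreducible polynomials}
If $n$ is prime, there are $(q^n-q)/n$ irreducible monic polynomials of
degree $n$ over the field with $q$ elements. In this section we lift
$n$ times this count to the Grothendieck ring.

Write $[n]=\{1,\dots,n\}$. For a sequence
$\lambda=(\lambda_1,\dots,\lambda_r)$ of positive integers with sum $n$,
let $\Sn_\lambda$ be the corresponding Young subgroup of the symmetric
group $\Sn_n$. Newton's expression of a power sum by complete symmetric
functions suggests the following

\begin{defi}
We set
$$\pi_n=\sum_{r\ge1}(-1)^{r-1}\sum_{\lambda_1+\dots+\lambda_r=n}
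\lambda_1\,[\Sn_n/\Sn_\lambda]\in B(\Sn_n).$$
\end{defi}

\begin{lem}\label{transitive}
For a subgroup $K$ of $\Sn_n$ we have $\varphi_K(\pi_n)=n$ if $K$ is
transitive on $[n]$, and $\varphi_K(\pi_n)=0$ otherwise.
\end{lem}

\begin{proof}
Suppose that $K$ has $m$ orbits. The fixed points of $K$ in
$\Sn_n/\Sn_\lambda$ are the ordered partitions of $[n]$ into $K$-stable
blocks of sizes $\lambda_1,\dots,\lambda_r$. For fixed $r$ and varying
$\lambda$ their number is the number $s(m,r)$ of surjections
$[m]\to[r]$. By symmetry, the first block has size $n/r$ on average.
Therefore
$$\varphi_K(\pi_n)=n\sum_{r\ge1}\frac{(-1)^{r-1}}{r}\,s(m,r).$$
The sum is the coefficient of $z^m/m!$ in $\log(1+(e^z-1))=z$.
\end{proof}

Let $F_n\subset\Aff^n$ be the variety of $n$-tuples of pairwise distinct
points, on which $\Sn_n$ acts freely.

\begin{lem}\label{gauss}
If $n$ is prime, the image of $\rho_{F_n}(\pi_n)$ in $\KV{k}$ is
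$\LL^n-\LL$.
\end{lem}

\begin{proof}
We compute in $\KV{k}$. The sum of the coefficients
$(-1)^{r-1}\lambda_1$ in the definition of $\pi_n$ is the coefficient of
$z^n$ in
$$\frac{z}{(1-z)^2}\Bigl(1+\frac{z}{1-z}\Bigr)^{-1}=\frac{z}{1-z},$$
so it is $1$. Each quotient $\Sn_\lambda\backslash\Aff^n$ is an affine
space, hence $\rho_{\Aff^n}(\pi_n)=\LL^n$. For the small diagonal
$\Delta$, on which the action is trivial, we get
$\rho_\Delta(\pi_n)=\LL$.

Stratify the complement of $F_n\cup\Delta$ according to which
coordinates are equal. Each invariant stratum is induced from the
stabilizer $N$ of a partition of $[n]$ into more than one and fewer than
$n$ blocks. As $n$ is prime, the blocks are not all of the same size, so
no subgroup of $N$ is transitive. By Lemma~\ref{transitive} the
restriction of $\pi_n$ to $N$ is zero. Now use the first two properties
of List~\ref{rho}.
\end{proof}

\section{Integral relations in the Grothendieck ring}
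This section is devoted to the proof of the following

\begin{thm}\label{main}
For each group $G$ there is a product $\sigma\in\Sigma$ such that
$$\LL\,\sigma\,\rho_Y(x)=0\quad\text{in }\KV{G\backslash Y}$$
for all varieties $Y$ with an action of $G$ and all $x\in I(G)$. In
particular, $\rho_Y(x)$ vanishes in $\St_{G\backslash Y}$ and in
$\Mhat_{G\backslash Y}$, and its direct image vanishes in $\St_k$ and
in $\Mhat_k$.
\end{thm}

We first show that the polynomial of Corollary~\ref{isotori} has many
more zeros than $\LL$.

\begin{prop}\label{adams}
Suppose that $\Z[A]\cong\Z[B]$ and that $G$ acts freely on $Y$. Let
$D(t)=\rho_Y(Q_A-Q_B)$. Then
$$(\LL^n-\LL)\,D(\LL^n)=0\quad\text{in }\KV{G\backslash Y}$$
for each prime $n$ which does not divide $|G|$.
\end{prop}

Put $\widetilde G=G\times\Sn_n$. This group acts on $A\times[n]$.

\begin{claim}\label{substitution}
We have $\pi_n\,Q_{A\times[n]}(t)=\pi_n\,Q_A(t^n)$ in
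$B(\widetilde G)[t]$.
\end{claim}

\begin{proof}
We compare the marks at a subgroup $K$ of $\widetilde G$. If $K$ is not
transitive on $[n]$, both are zero by Lemma~\ref{transitive}. Otherwise
$n$ divides $|K|$, so $K$ contains an element of order $n$. Its
component in $G$ is trivial because $n$ does not divide $|G|$, and its
component in $\Sn_n$ is an $n$-cycle. Hence the orbits of $K$ on
$A\times[n]$ are the sets $O\times[n]$, where $O$ runs through the
orbits of $K$ on $A$. By (\ref{marksQ}), both marks are
$n\prod_O(t^{n|O|}-1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{adams}]
The group $\widetilde G$ acts freely on $\widetilde Y=Y\times F_n$, and
the $\widetilde G$-lattices $\Z[A\times[n]]$ and $\Z[B\times[n]]$ are
isomorphic. Corollary~\ref{isotori} gives
$$\rho_{\widetilde Y}\bigl(Q_{A\times[n]}-Q_{B\times[n]}\bigr)(\LL)=0 .$$
We multiply by $\rho_{\widetilde Y}(\pi_n)$ and apply
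Claim~\ref{substitution} to $A$ and to $B$. By the last two properties
of List~\ref{rho}, the result is the identity
$$D(\LL^n)\boxtimes\rho_{F_n}(\pi_n)=0$$
over $(G\backslash Y)\times(\Sn_n\backslash F_n)$. Its direct image
under the first projection is the assertion, by Lemma~\ref{gauss}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with a free action. Let $x=[A]-[B]$ with $\Z[A]\cong\Z[B]$,
and let $d=|A|=|B|$, which we may assume to be positive. By
Remark~\ref{coefficients} we can write
$$D(t)=c_0+c_1t+\dots+c_{d-1}t^{d-1},\qquad c_{d-1}=-\rho_Y(x).$$
Choose primes $n_1<\dots<n_d$ which do not divide $|G|$, and put
$w=\prod_i(\LL^{n_i}-\LL)$. Proposition~\ref{adams} says that the
Vandermonde matrix of $\LL^{n_1},\dots,\LL^{n_d}$ annihilates the vector
$(wc_0,\dots,wc_{d-1})$. Multiplying with the adjugate matrix we find
$$\prod_i(\LL^{n_i}-\LL)\prod_{i<j}(\LL^{n_j}-\LL^{n_i})\cdot\rho_Y(x)=0.$$
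Now $I(G)$ is a finitely generated abelian group. Hence there are
$e\ge1$ and $\sigma\in\Sigma$, depending only on $G$, such that
$\LL^e\sigma$ annihilates the $\Z[\LL]$-module $V$ generated by
$\rho_Y(I(G))$.

Next we show that we can take $e=1$. The number of orbits of a subgroup
$H$ on $A$ is the rank of $\Z[A]^H$, so $\epsilon_A=\epsilon_B$. Thus
Corollary~\ref{isotori} gives
$$\rho_Y(\Lambda_A-\Lambda_B)(\LL)=0 .$$
As $\Z[\Sym^jA]=\Sym^j\Z[A]$, the classes of $\Sym^jA$ and $\Sym^jB$ are
congruent modulo $I(G)$. By Remark~\ref{coefficients}, all coefficients
of $\Lambda_A-\Lambda_B=-xt+\dots$ therefore lie in $I(G)$. We conclude
that $\LL\rho_Y(x)\in\LL^2V$ for all $x\in I(G)$. Hence
$\LL V=\LL^2V=\dots=\LL^eV$, and $\LL\sigma V=0$.

Finally, let the action be arbitrary. For a subgroup $J$ with normalizer
$N$, let $Y_J\subset Y$ be the locally closed subvariety whose geometric
points have stabilizer exactly $J$. Then $Y$ is the disjoint union of
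the $G\times^NY_J$, with $J$ running through the subgroups up to
conjugacy. The group $N/J$ acts freely on $Y_J$, and
$$N\backslash(Y_J\times A)=(N/J)\backslash\bigl(Y_J\times(J\backslash A)\bigr).$$
The lattice $\Z[J\backslash A]$ is the module of $J$-coinvariants of
$\Z[A]$, so $[J\backslash A]-[J\backslash B]$ lies in $I(N/J)$. Thus the
product of the elements $\sigma$ found above for the groups $N/J$ has
the required property.
\end{proof}

\section{The comparison with integral motives}\label{seccomparison}
For a field $K$, let $\Lat_K$ be the Grothendieck group, with respect to
direct sums, of lattices with a continuous action of the absolute Galois
group of $K$. A finite $K$-scheme $X$ determines the permutation lattice
$\Z[X]:=\Z[X(\overline K)]$ and an integral Chow motive $M(X)$. The
Grothendieck ring of Chow motives is also taken with respect to direct
sums, and $\LL$ stands for the Lefschetz motive there.

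\begin{thm}\label{comparison}
Let $X_1,\dots,X_r$ be varieties which are quasi-finite over $S$, and
let $x=\sum_ia_i[X_i]\LL^{e_i}\in\M_S$ with $a_i,e_i\in\Z$. The
following conditions are equivalent.
\begin{enumerate}
\item $x=0$ in $\St_S$.
\item $x=0$ in $\Mhat_S$.
\item For all $s\in S$ we have $\sum_ia_i[\Z[X_{i,s}]]\,t^{e_i}=0$ in
$\Lat_{\kappa(s)}[t,t^{-1}]$.
\item For all $s\in S$ we have $\sum_ia_i[M(X_{i,s})]\,\LL^{e_i}=0$ in
the Grothendieck ring of integral Chow motives over $\kappa(s)$.
\end{enumerate}
\end{thm}

So the homomorphism $\St_S\to\Mhat_S$ is injective on the
$\Sigma^{-1}\Z[\LL^{\pm1}]$-algebra generated by the quasi-finite
varieties. We need two lemmas.

\begin{lem}\label{numerical}
There is an additive map $\nu\colon\Mhat_K\to\Lat_K((t^{-1}))$ which
sends $[X]\LL^e$ to $[\Z[X]]\,t^e$ for each finite $K$-scheme $X$. On
$\M_K$ it factors through the Grothendieck ring of integral Chow
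motives.
\end{lem}

\begin{proof}
For a smooth projective variety $X$, let $N_i(X)$ be the Galois lattice
of $i$-dimensional cycles on $X_{\overline K}$ modulo numerical
equivalence. Correspondences act on these lattices, so $N_i$ extends to
an additive functor on integral Chow motives, with
$N_i(M\otimes\LL)=N_{i-1}(M)$. By Bittner's presentation of $\KV{K}$ by
smooth projective varieties and blow-up relations \cite{euler}, and by
the blow-up formula for motives, $[X]\mapsto[M(X)]$ defines a
homomorphism on $\M_K$. We compose it with
$[M]\mapsto\sum_i[N_i(M)]\,t^i$.

By resolution of singularities, the class of a variety of dimension $m$
is a combination of classes of smooth projective varieties of dimension
at most $m$. So its image has degree at most $m$ in $t$, and the map
extends to the completion.
\end{proof}

\begin{lem}\label{stable}
Let $A$ and $B$ be $G$-sets such that
$\Z[A]\oplus M\cong\Z[B]\oplus M$ for some $G$-lattice $M$. Then
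$[A]-[B]\in I(G)$.
\end{lem}

\begin{proof}
By the Krull--Schmidt theorem over $\Z_p[G]$, the lattices $\Z[A]$ and
$\Z[B]$ are in the same genus. Theorem~\ref{classical}(1) gives
$\Z[A]\oplus\Z[G]\cong\Z[B]\oplus P$. Adding $M$, we see that
$P\oplus M'\cong\Z[G]\oplus M'$ for $M'=\Z[B]\oplus M$. With $C$ as in
Theorem~\ref{classical}(3) we obtain
$$\Z[A\sqcup G\sqcup C]\cong\Z[B]\oplus P\oplus\Z[C]
\cong\Z[B\sqcup G\sqcup C].\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{comparison}]
Clearly (1) implies (2). By Lemma~\ref{numerical}, each of (2) and (4)
implies (3).

Assume (3), fix $s\in S$ and put $K=\kappa(s)$. Collecting terms, we
write
$$x_s=\sum_e([A_e]-[B_e])\,\LL^e$$
with finite \'etale $K$-schemes $A_e$ and $B_e$. By assumption there are
lattices $M_e$ with $\Z[A_e]\oplus M_e\cong\Z[B_e]\oplus M_e$. Choose a
finite Galois extension $E/K$ whose group $G$ acts on all of these. By
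Lemma~\ref{stable}, after adding the same finite \'etale scheme to $A_e$
and to $B_e$ we have $\Z[A_e]\cong\Z[B_e]$.

An equivariant homomorphism between permutation lattices is the same
thing as an integral correspondence between the finite \'etale schemes.
Hence $M(A_e)\cong M(B_e)$, which proves (4). Furthermore,
Theorem~\ref{main} for $Y=\Spec E$ shows that $x_s$ is annihilated by an
element of $\Sigma$.

If $s$ is a generic point of $S$, then $\M_{\kappa(s)}$ is the direct
limit of the $\M_U$ over the open neighborhoods $U$ of $s$. So an
element of $\Sigma$ annihilates the restriction of $x$ to some such $U$.
As $\M_S=\M_U\times\M_{S-U}$, noetherian induction yields (1).
\end{proof}

\begin{cor}\label{fields}
Two finite \'etale $K$-schemes $A$ and $B$ have the same class in
$\St_K$, or equivalently in $\Mhat_K$, if and only if
$\Z[A\sqcup C]\cong\Z[B\sqcup C]$ for some finite \'etale $K$-scheme
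$C$.
\end{cor}

\begin{rem}\label{scott}
Scott \cite{Scott} found two non-conjugate subgroups $H$ and $H'$ of
index $203$ in $G=\operatorname{PSL}_2(\mathbb{F}_{29})$ with
$\Z[G/H]\cong\Z[G/H']$. So each Galois extension of $K$ with this group
contains two non-isomorphic extensions with the same class in $\St_K$.

Likewise, let $Y\to X$ be a connected \'etale $G$-cover of a smooth
projective complex curve of genus at least $3$. The curves
$H\backslash Y$ and $H'\backslash Y$ have isomorphic Jacobians, as
observed by Prasad \cite{Prasad}. By Theorem~\ref{main} they have the
same class in $\St_{\C}$. If $X$ is very general, its uniformizing group
is maximal \cite{Greenberg} and not arithmetic, hence equal to its
commensurator by the theorem of Margulis. An isomorphism of the two
curves would then make $H$ and $H'$ conjugate. Thus a curve is not
determined by its class in $\St_{\C}$ or in $\Mhat_{\C}$.
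\end{rem}

\section{Some consequences for motivic measures}
Rationally, the ideal $I(G)$ is described by marks.

\begin{lem}\label{hypo}
An element $x\in B(G)$ has a nonzero multiple in $I(G)$ if and only if
$\varphi_H(x)=0$ for all hypo-elementary subgroups $H$.
\end{lem}

\begin{proof}
The condition is necessary by Theorem~\ref{classical}(4). Conversely, if
it holds for $x=[A]-[B]$, parts (4) and (1) of that theorem give
$\Z[A]\oplus\Z[G]\cong\Z[B]\oplus P$. With $h$ as in part (2) we get
$hx\in I(G)$.
\end{proof}

\begin{prop}\label{induction}
For each group $G$ there are integers $m\ge1$ and $a_H$, where $H$ runs
through the hypo-elementary subgroups, such that
$$m\,[G\backslash Y]=\sum_Ha_H\,[H\backslash Y]
\quad\text{in }\St_{G\backslash Y}$$
for all varieties $Y$ with an action of $G$. An element of
$\St_{G\backslash Y}$ whose pullbacks to these $H\backslash Y$ vanish is
annihilated by $m$.
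\end{prop}

\begin{proof}
Subgroups of hypo-elementary groups are hypo-elementary, and the matrix
of marks is triangular with nonzero diagonal. So some rational
combination of the $[G/H]$ has mark $1$ at all hypo-elementary
subgroups. Apply Lemma~\ref{hypo} and Theorem~\ref{main}. The second
assertion follows from the projection formula.
\end{proof}

A \emph{motivic measure} over $K$ is a ring homomorphism $\mu$ from
$\KV{K}$ to a field. If $E/K$ is a Galois extension with group $G$, then
$\mu\circ\rho_{\Spec E}$ is a ring homomorphism from $B(G)$ to a field
of characteristic zero. It is therefore the mark of a subgroup, unique
up to conjugacy, which we call the \emph{decomposition group} of $\mu$
in $G$. For the trace of a Galois element $g$ on \'etale cohomology with
compact support, this is the cyclic group generated by $g$.

\begin{thm}\label{measures}
If $\mu(\LL)$ is neither zero nor a root of unity, all decomposition
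groups of $\mu$ are hypo-elementary.
\end{thm}

\begin{proof}
The measure factors through $\St_K$, so $\mu\circ\rho_{\Spec E}=\varphi_H$
vanishes on $I(G)$ by Theorem~\ref{main}. There is an element of $B(G)$
whose only nonzero mark is $\varphi_H$. If $H$ were not hypo-elementary,
a nonzero multiple of it would lie in $I(G)$ by Lemma~\ref{hypo}.
\end{proof}

The virtual Poincar\'e polynomial of McCrory and Parusi\'nski \cite{MP}
is a motivic measure over $\R$ which sends $\LL$ to a variable and
vanishes on varieties without real points.

\begin{cor}
Suppose that there is a motivic measure $\mu$ over $K$ which vanishes on
all varieties without rational points, and that $\mu(\LL)$ is neither
zero nor a root of unity. Then each finite Galois group over $K$ is
hypo-elementary.
\end{cor}

\begin{proof}
The measure vanishes on all proper extensions of $K$, so its
decomposition group in $G$ is $G$ itself.
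\end{proof}

In particular, no such measure exists over a number field or over
$\C((s))((t))$, as these fields have extensions with group $(\Z/6)^2$.

Finally, Ganz's relation extends to arbitrary isogenies of coprime
degrees. Let us say that $x=[A]-[A']\in B(G)$ has \emph{level $m$} if
there are equivariant maps $f\colon\Z[A]\to\Z[A']$ and
$f'\colon\Z[A']\to\Z[A]$ both of whose compositions are multiplication
by $m$.

\begin{prop}
Suppose that $x\in B(G)$ and $y\in B(G')$ have coprime levels $m$ and
$n$. Then $\rho_Y(x)\boxtimes\rho_{Y'}(y)$ vanishes in
$\St_{(G\backslash Y)\times(G'\backslash Y')}$ for all $G$-varieties $Y$
and $G'$-varieties $Y'$.
\end{prop}

\begin{proof}
Write $y=[B]-[B']$, with maps $g$ and $g'$, and let $um+vn=1$. As in
\cite[Lemma~2.1]{BL}, the matrices
$$\begin{pmatrix}g&uf'\\f&-vg'\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}vg'&uf'\\f&-g\end{pmatrix}$$
are inverse isomorphisms between $\Z[A\times B]\oplus\Z[A'\times B']$
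and $\Z[A\times B']\oplus\Z[A'\times B]$. So $xy\in I(G\times G')$, and
Theorem~\ref{main} applies to $Y\times Y'$.
\end{proof}

\section{The motivic nearby fiber of a quotient}
Let $k$ be algebraically closed. For a function $f\colon X\to\Aff^1$
with zero locus $X_0$, Bittner \cite{nearby} constructed an
$\M_k$-linear nearby cycle morphism
$\Psi_f\colon\M_X\to\M_{X_0}^{\hat\mu}$. If $Z$ is smooth and connected
and $p\colon Z\to X$ is proper, it sends $[Z]$ to $p_{0!}\psi_{fp}$.
Here $\psi_{fp}$ is the motivic nearby fiber and $p_0$ is the induced
map of zero loci. We denote the motivic zeta function of $f$ by
$S(f)(T)$.

\begin{prop}
Let $G$ act on an irreducible variety $Y$, and let $f$ be a function on
$X=G\backslash Y$. Let $H$ and $H'$ be subgroups with
$\Z[G/H]\cong\Z[G/H']$ such that $H\backslash Y$ and $H'\backslash Y$
are smooth, and let $p$ and $p'$ be their projections to $X$. With
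$\sigma$ as in Theorem~\ref{main} we have
$$\sigma\,p_{0!}\psi_{fp}=\sigma\,p'_{0!}\psi_{fp'}
\quad\text{in }\M_{X_0}^{\hat\mu}.$$
If the action is free, then also
$\sigma\,p_{0!}S(fp)(T)=\sigma\,p'_{0!}S(fp')(T)$.
\end{prop}

\begin{proof}
By Theorem~\ref{main} we have
$\sigma[H\backslash Y]=\sigma[H'\backslash Y]$ in $\M_X$. Applying
$\Psi_f$ gives the first identity. If the action is free, $p$ is \'etale
and $X$ is smooth, so $S(fp)(T)=p_0^*S(f)(T)$ by \cite{nearby}. Hence
$p_{0!}S(fp)(T)$ is the product of $S(f)(T)$ with the restriction of
$[H\backslash Y]$ to $X_0$, and similarly for $p'$.
\end{proof}

\end{document}
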